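\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\ge{\geqslant}
\def\le{\leqslant}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Width, rank and injectivity radius in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\begin{abstract}
Gromov conjectured that if a group acts on a hyperbolic space with
large minimal displacement, then its subgroups are free until their
rank is exponential in the displacement. We prove this conjecture.
For a closed manifold with curvature at most $-1$ and injectivity
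radius $R \ge 1$, the bound on the rank is $10^{-7} e^R / R^2$. It
follows that in every dimension $n \ge 3$, every Morse function on
such a manifold has a level set whose first Betti number is
exponentially large in $R$.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected $n$-manifold. Given a Morse function
$f \colon M \to \R$, with distinct critical values, consider the
largest rational first Betti number of a regular level set
$F_t = f^{-1}(t)$. We call the minimum of this number over all Morse
functions the \emph{width} of $M$. If $M$ is an orientable
$3$-manifold, the first Betti number of $F_t$ is twice its total
genus, and so, up to a factor of two, this is the complexity which
arises from the thin position of Scharlemann and Thompson \cite{st}.

For hyperbolic $3$-manifolds, width is governed by area. Hoffoss and
Maher \cite{hm} compare it linearly with the least possible maximal
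area of the level sets of a Morse function. (One of their two
inequalities uses a statement of Pitts and Rubinstein, for which see
\cite{kls}.) If $M$ has injectivity radius $R$, then some level set
bisects an embedded ball of radius $R$, and so the width is at least
of order $e^R$. The corresponding bound for Heegaard genus is due to
Bachman, Cooper and White \cite{bcw}. These arguments pass from
topology to area by the Gauss--Bonnet formula, so they need the level
sets to be surfaces.

In higher dimensions, Gromov \cite{gromov09} obtains lower bounds on
the complexity of level sets from the fundamental group instead. The
\emph{rank} of a group is the least size of a generating set, and a
group is \emph{$k$-free} if all of its subgroups of rank at most $k$
are free. For a group $\Gamma$ acting by isometries on a metric space
$X$, the \emph{minimal displacement} is the infimum of $d(x, gx)$ over
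all $x \in X$ and all nontrivial $g \in \Gamma$. For the action of
$\pi_1 M$ on the universal cover of a closed negatively curved
manifold, this is the length $\sys(M)$ of the shortest closed
geodesic, which is twice the injectivity radius.

Gromov stated in \cite[5.3.A]{gromov87} that a group acting on a
$\delta$-hyperbolic space is $k$-free once the minimal displacement
exceeds a threshold of order $\delta \log k$. He later posed this as
a conjecture \cite[Section 2.4]{gromov09}; see \cite{bel, bd} for the
history. The existence of some threshold is known, by work of Delzant
\cite{delzant} for $k = 2$, and of Kapovich and Weidmann \cite{kw},
Arzhantseva \cite{arz} and Gromov \cite{gromov09} in general.
Avramidi and Delzant \cite{ad1} prove an analogue for ideals in group
rings, and apply it to the fibers of maps in \cite{ad2}. To our
knowledge, the thresholds previously obtained in this generality all
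grow at least linearly in $k$. The conjectured growth was established
by Belolipetsky \cite{bel} for congruence covers of arithmetic
hyperbolic $3$-manifolds, and by Belolipetsky and D\'oria \cite{bd}
for certain towers of covers of any closed hyperbolic $3$-manifold.

\subsection{Results}

Logarithms are natural, and we set
\[ N(R) = 10^{-7} \, \frac{e^R}{R^2}. \]
Our convention for $\delta$-hyperbolicity is the four point condition,
recalled in Section \ref{section:chain}. We prove Gromov's conjecture
in the following form.

\begin{theorem} \label{theorem:free}
Let $\Gamma$ act by isometries on a geodesic metric space $X$, and let
$H \le \Gamma$ be a subgroup of rank at most $k$, where $k \ge 1$.
Suppose that either
\begin{enumerate}[(i)]
\item $X$ is $\delta$-hyperbolic, with $\delta > 0$, and the minimal
displacement is at least $(7 \log k + 133) \delta$; or
\item $X$ is $\mathrm{CAT}(-1)$, the minimal displacement is at least
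$2R$ for some $R \ge 1$, and $k \le N(R)$.
\end{enumerate}
Then $H$ is free, and its orbit maps to $X$ are quasi-isometric
embeddings.
\end{theorem}

We do not assume that $X$ is proper, and the constants do not depend
on any notion of dimension or growth for $X$. As a consequence, the
three-dimensional lower bound on width holds in all dimensions, with
the same exponent.

\begin{theorem} \label{theorem:width}
Let $M$ be a closed connected Riemannian manifold of dimension
$n \ge 3$, with sectional curvature at most $-1$ and injectivity
radius at least $R \ge 1$.
\begin{enumerate}[(i)]
\item Every Morse function on $M$ has a regular level set with a
component whose first Betti number is greater than $(N(R) - 1)/2$.
\item Every piecewise linear map from $M$ to a compact polyhedron of
dimension at most $n - 2$ has a fiber with a component whose
fundamental group has rank greater than $N(R)$.
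\end{enumerate}
\end{theorem}

An area argument shows that a closed hyperbolic surface of genus $g$
has systole at most $2 \log g + O(1)$. Theorem \ref{theorem:free}
extends this to all dimensions, with rank in place of genus.

\begin{corollary} \label{cor:systole}
There is an absolute constant $C$ such that, if $M$ is a closed
connected manifold of dimension at least two with sectional curvature
at most $-1$, and $\pi_1 M$ has rank $r$, then
\[ \sys(M) \le 2 \log r + 4 \log \log (r + 2) + C. \]
\end{corollary}

Buser and Sarnak \cite{bus} constructed hyperbolic surfaces of
arbitrarily large genus $g$ with systole at least
$\frac{4}{3} \log g - O(1)$. So the logarithmic growth in Theorem
\ref{theorem:free} is optimal. We do not know whether the exponent in
$N(R)$ is optimal, but any increase in it would lower the coefficient
$2$ in the classical bound for surfaces.

Murillo \cite{murillo} showed that a closed arithmetic hyperbolic
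$n$-manifold of the first type has a sequence of congruence covers
$M_i$, with volumes tending to infinity, such that
$\sys(M_i) \ge \frac{8}{n(n+1)} \log \vol(M_i) - O(1)$. Substituting
this in the theorems above gives polynomial growth.

\begin{corollary}
For these covers, with $n \ge 3$, there is a constant $c > 0$ such
that for all large $i$, the group $\pi_1 M_i$ is $k_i$-free and $M_i$
has width at least $k_i$, where
\[ k_i \ge c \, \frac{\vol(M_i)^{4/(n(n+1))}}{(\log \vol(M_i))^2}. \]
\end{corollary}

Our methods only concern the fundamental group. We do not obtain a
logarithmic threshold for the group ring theorem of \cite{ad1}.

\subsection{Outline}

We prove Theorem \ref{theorem:free} in Section \ref{section:free}. We
represent $H$ by a graph in $X/H$ of nearly minimal length, which has
at most $3k$ edges, and divide the edges into long ones and short
ones. Such \emph{carrier graphs} were used by White \cite{white} to
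bound injectivity radius in terms of rank in dimension three, and the
division into long and short edges appears in the work of Biringer
and Souto \cite{bs}. If the minimal displacement exceeds the total
length of the short edges, then these form a forest. This is not
available to us, as our displacement is only of order $\log k$, and
the short edges may well form many cycles.

We therefore allow the preimage of the short edges to have infinite
components, which we call \emph{clusters}. If the minimal
displacement is at least $2R$, then a ball of radius $R$ meets each
orbit at most once, and so contains at most a constant times $kR$
points of a unit subdivision of the clusters. The main new step is
Proposition \ref{prop:sparse}. It says that a path which visits far
fewer than $e^R / R$ points in each ball of radius $R$ must pass close
to every point of the geodesic joining its endpoints, however long the
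path is. A horocycle in the hyperbolic plane has about $e^R$ such
points in a ball, so the exponent here is sharp. This may be viewed as
a version, at a single scale, of the fact that sets of Hausdorff
dimension less than one are totally disconnected; compare the theorem
of Liu and Wang \cite{lw} on groups with critical exponent less than
one.

We use Proposition \ref{prop:sparse} twice. Together with the
minimality of the graph, it shows that the long edges join the
clusters in the pattern of a tree, so $H$ is a free product of cluster
stabilizers and a free group. It also shows that a cluster with
nontrivial stabilizer has more than one end. Stallings' theorem and
induction on the rank then show that $H$ is free.

In Section \ref{section:width} we deduce Theorem \ref{theorem:width},
following the approach of Gromov \cite{gromov09}.

\section{Rank bounds displacement} \label{section:free}

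We begin with an inequality which holds under either hypothesis of
Theorem \ref{theorem:free}, and which is the only geometric property
of $X$ that we shall need.

\subsection{The chain inequality} \label{section:chain}

The Gromov product of $x$ and $y$ based at $o$ is
\[ (x|y)_o = \tfrac{1}{2} \big( d(o,x) + d(o,y) - d(x,y) \big), \]
and $X$ is \emph{$\delta$-hyperbolic} if
$(x|z)_o \ge \min \{ (x|y)_o, (y|z)_o \} - \delta$ for all $o, x, y$
and $z$. When the basepoint $o$ is understood, we write
\[ \rho(x,y) = e^{-(x|y)_o}, \qquad h(x) = \rho(x,x) = e^{-d(o,x)}, \]
and call $h(x)$ the \emph{height} of $x$.

\begin{definition}
A geodesic metric space $X$ satisfies the \emph{chain inequality} if
for every basepoint $o$, and all points $x_0, \ldots, x_m$ with
$m \ge 1$,
\begin{equation} \label{eq:chain}
\rho(x_0, x_m) \le 2 \sum_{i=1}^m \rho(x_{i-1}, x_i).
\end{equation}
\end{definition}

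\begin{proposition} \label{prop:chain}
The chain inequality holds in $\mathrm{CAT}(-1)$ spaces, and in
$\delta$-hyperbolic geodesic spaces with $\delta \le \frac12 \log 2$.
\end{proposition}

\begin{proof}
Nica and \v{S}pakula \cite{ns} show that $\mathrm{CAT}(-1)$ spaces are
\emph{strongly hyperbolic}, which means that
$\rho(x,z) \le \rho(x,y) + \rho(y,z)$ for all $o, x, y$ and $z$. This
implies \eqref{eq:chain}.

In the second case
$\rho(x,z) \le \sqrt{2} \max \{ \rho(x,y), \rho(y,z) \}$, and we use
the standard induction on $m$, which goes back to Frink \cite{frink}.
Let $S$ be the sum in \eqref{eq:chain}, and let $j \ge 0$ be maximal
such that its first $j$ terms add up to at most $S/2$. Then
$\rho(x_j, x_{j+1}) \le S$. By induction $\rho(x_0, x_j) \le S$ if
$j > 0$, and $\rho(x_{j+1}, x_m) \le S$ if $j + 1 < m$. Therefore
$\rho(x_0, x_m) \le (\sqrt{2})^2 S$.
\end{proof}

We shall prove the following statement.

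\begin{theorem} \label{theorem:chain}
Let $X$ satisfy the chain inequality, and let $\Gamma$ act on $X$ by
isometries, with minimal displacement at least $2R$, where $R \ge 1$.
If $1 \le k \le N(R)$, then every subgroup $H \le \Gamma$ of rank at
most $k$ is free, and its orbit maps are quasi-isometric embeddings.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:free}, assuming Theorem
\ref{theorem:chain}]
Case (ii) follows from Proposition \ref{prop:chain}. For case (i),
note that for $u \ge 0$,
\[ N(23 + u) = \frac{N(23) \, e^u}{(1 + u/23)^2} \ge e^{21u/23}, \]
as $N(23) > 1$. In particular,
\begin{equation} \label{eq:log}
N(R) \ge k \quad \text{whenever} \quad R \ge 1.1 \log k + 23.
\end{equation}
Multiply the metric by $(\log 2)/(2\delta)$, so that the chain
inequality holds. The minimal displacement is now at least
$\frac12 \log 2 \, (7 \log k + 133) \ge 2(1.1 \log k + 23)$, and so
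Theorem \ref{theorem:chain} applies.
\end{proof}

For the rest of Section \ref{section:free} we fix $X$, $\Gamma$ and
$R$ as in Theorem \ref{theorem:chain}. The conditions $R \ge 1$ and
$N(R) \ge 1$ force $R > 22$. We set
\begin{equation} \label{eq:constants}
s = 10^{-6} \, \frac{e^R}{R} = 10 R \, N(R), \qquad
q = \log (16 s) \le R - 14.
\end{equation}
We now record some elementary consequences of the chain inequality.

\begin{proposition} \label{prop:basic}
Fix a basepoint $o \in X$.
\begin{enumerate}[(i)]
\item $(x|z)_o \ge \min \{ (x|y)_o, (y|z)_o \} - \frac32$ for all
$x, y$ and $z$.
\item Any geodesic from $a$ to $b$ contains a point within distance
$(a|b)_o + 3$ of $o$.
\item Let $Q \subset X$, and suppose that $\rho(x,y) \le W$ and
$h(x) \ge t > 0$ for all $x, y \in Q$, including $x = y$. Then $Q$ lies
in a closed ball of radius $\log(W/t) + 3$.
\end{enumerate}
\end{proposition}

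\begin{proof}
Part (i) is the case $m = 2$ of \eqref{eq:chain}, as
$\log 4 < \frac32$.

For (ii), by continuity there is a point $p$ on the geodesic with
$(a|p)_o = (p|b)_o$. These two products add up to $(a|b)_o + d(o,p)$,
so (i) gives
$(a|b)_o \ge \frac12 \big( (a|b)_o + d(o,p) \big) - \frac32$.

For (iii), we may assume that $W \le 1$, and that $Q$ contains a point
$x_0$. As $h(x_0) \le W$, there is a point $z$ on a geodesic from $o$
to $x_0$ with $d(o,z) = \log(1/W)$. For any $x \in Q$, part (i) gives
$(z|x)_o \ge \log(1/W) - \frac32$, and so
\[ d(z,x) = d(o,z) + d(o,x) - 2(z|x)_o \le \log(W/t) + 3. \qedhere \]
\end{proof}

We shall also use the usual local to global property of hyperbolic
spaces. We say that a finite or infinite sequence $(o_i)$ in $X$ is
\emph{straight} if $d(o_i, o_{i+1}) \ge 11$ and
$(o_{i-1}|o_{i+1})_{o_i} \le 3$ wherever these are defined.

\begin{proposition} \label{prop:straight}
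If $(o_i)$ is straight, then
\[ d(o_i, o_j) \ge \frac{2}{11} \sum_{l=i}^{j-1} d(o_l, o_{l+1}) \]
for $i < j$, and $(o_i|o_j)_{o_l} \le 6$ for $i < l < j$.
\end{proposition}

\begin{proof}
Fix $i$. We show by induction on $j \ge i$ that
$(o_i|o_{j+1})_{o_j} \le \frac92$, which is trivial for $j = i$. For
$j > i$, the inductive hypothesis gives
\begin{equation} \label{eq:behind}
(o_i|o_{j-1})_{o_j} = d(o_{j-1}, o_j) - (o_i|o_j)_{o_{j-1}} \ge
\tfrac{13}{2}.
\end{equation}
By Proposition \ref{prop:basic}(i),
$3 \ge \min \{ \frac{13}{2}, (o_i|o_{j+1})_{o_j} \} - \frac32$, which
completes the induction. It follows that
$d(o_i, o_{j+1}) \ge d(o_i, o_j) + d(o_j, o_{j+1}) - 9$, and this gives
the first inequality.

For the second, apply \eqref{eq:behind} to the sequence and to its
reverse, to see that $(o_i|o_{l-1})_{o_l}$ and $(o_j|o_{l+1})_{o_l}$
are both at least $\frac{13}{2}$. Two applications of Proposition
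\ref{prop:basic}(i) then give
$3 \ge \min \{ \frac{13}{2}, (o_i|o_j)_{o_l} \} - 3$.
\end{proof}

\subsection{Sparse sets}

\begin{definition}
A subset $Z \subset X$ is \emph{sparse} if every open ball of radius
$R$ in $X$ contains at most $s$ points of $Z$. A \emph{path} in $Z$ is
a finite nonempty sequence of points of $Z$ in which consecutive points
are at distance at most $1$. It is \emph{simple} if its points are
distinct.
\end{definition}

In this subsection we prove the following estimate.

\begin{proposition} \label{prop:sparse}
Let $Z$ be sparse, and let $P$ be a path in $Z$ from $a$ to $b$. Then
for every $o \in X$, some point of $P$ lies within distance
$(a|b)_o + q$ of $o$.
\end{proposition}

Fix the basepoint $o$, and let $\theta = e^{7 - R}$. We define the
\emph{size} of a path $P$ to be
\[ w(P) = \max_{x, y \in P} \rho(x,y), \]
where $x = y$ is allowed. So every point of $P$ has height at most
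$w(P)$, with equality if $P$ is a single point. We say that $x \in P$
is \emph{high in $P$} if $h(x) \ge \theta w(P)$, and \emph{low in $P$}
otherwise. By Proposition \ref{prop:basic}(iii), the high points lie in
a closed ball of radius $R - 4$, so
\begin{equation} \label{eq:high}
\text{a simple path in $Z$ has at most $s$ high points.}
\end{equation}

Suppose that a path is cut into consecutive disjoint subpaths
$P_1, \ldots, P_m$. If $x$ is the last point of $P_l$ and $y$ is the
first point of $P_{l+1}$, then $(x|y)_o \ge d(o,x) - 1$, and so
$\rho(x,y) \le e \, w(P_l)$. As $2(1 + e) < 8$, the chain inequality
gives
\begin{equation} \label{eq:pieces}
\rho(x,y) \le 8 \sum_{l=i}^{j} w(P_l) \qquad
\text{for } x \in P_i, \ y \in P_j, \ i \le j.
\end{equation}

We now show that a definite fraction of the size of a path is always
accounted for by its high points.

\begin{claim} \label{claim:mass}
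For every simple path $P$ in $Z$, the heights of the points which are
high in $P$ add up to at least $w(P)/16$.
\end{claim}

\begin{proof}
We use induction on the number of points of $P$. The claim is clear
for a single point, so suppose that $P$ has at least two points, and
write $w = w(P)$.

Cut $P$ into consecutive \emph{pieces}, as follows. Each high point is
a piece by itself, and each maximal run of low points is a piece. If
there are no high points, we instead cut $P$ anywhere into two nonempty
pieces. Call the pieces made of low points \emph{low pieces}. Each of
them has fewer points than $P$, and by \eqref{eq:high} there are at
most $2s$ of them. Let $S$ be the sum of the sizes of all the pieces,
so that
\[ w \le 8 S \]
by \eqref{eq:pieces}. The size of a single point is its height, so it
suffices to show that the sizes of the low pieces add up to at most
$S/2$.

The low pieces of size less than $\theta w$ have total size at most
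\begin{equation} \label{eq:narrow}
2 s \theta w \le 16 s \theta S.
\end{equation}
Call the other low pieces \emph{wide}. Say that a point is
\emph{marked} if it lies in a wide piece $E$ and is high in $E$. By the
inductive hypothesis, the total size of the wide pieces is at most $16$
times the sum of the heights of the marked points. We now estimate
this sum.

A marked point is low in $P$, and is high in a piece of size at least
$\theta w$, so its height lies in $[\theta^2 w, \theta w)$. This range
is covered by the intervals $[t_j, e t_j)$, where
\[ t_j = \theta w e^{-j}, \qquad 1 \le j \le \lceil R - 7 \rceil, \]
and there are at most $R$ of these. Fix $j$, let $Q_j$ be the set of
marked points with height in $[t_j, e t_j)$, and set
\[ \lambda = e t_j / \theta \le w \le 8S. \]
If a piece $E$ contains a point $x \in Q_j$, then
$w(E) \le h(x)/\theta < \lambda$.

Define the \emph{position} of a piece to be the sum of the sizes of all
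the pieces which precede it. Positions lie in $[0, S)$, which is
covered by at most $S/\lambda + 1 \le 9S/\lambda$ intervals of length
$\lambda$. Suppose that $x, y \in Q_j$ lie in pieces whose positions
are in the same interval. The sizes of these pieces, and of all the
pieces between them, add up to at most $2 \lambda$, so
$\rho(x,y) \le 16 \lambda$ by \eqref{eq:pieces}. By Proposition
\ref{prop:basic}(iii), the points of $Q_j$ corresponding to a single
interval therefore lie in a closed ball of radius
\[ \log(16 \lambda / t_j) + 3 = R - 3 + \log 16 < R, \]
and so there are at most $s$ of them. Hence
\[ \sum_{x \in Q_j} h(x) \le \frac{9S}{\lambda} \cdot s \cdot e t_j =
9 s \theta S. \]

Summing over $j$, we find that the wide pieces have total size at most
$144 R s \theta S$. Together with \eqref{eq:narrow}, this shows that
the low pieces have total size at most
\[ 160 R s \theta S = 160 \cdot 10^{-6} e^7 S < S/2, \]
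as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
By erasing loops we may assume that $P$ is simple. By Claim
\ref{claim:mass} and \eqref{eq:high}, some point $x \in P$ has
\[ h(x) \ge \frac{w(P)}{16 s} \ge \frac{\rho(a,b)}{16 s}. \]
Taking logarithms gives $d(o,x) \le (a|b)_o + q$.
\end{proof}

\subsection{Carrier graphs}

Let $H \le \Gamma$ be a nontrivial subgroup of rank at most $k$, where
$k \le N(R)$. Our graphs may have loops and multiple edges.

\begin{definition}
A \emph{carrier} for $H$ consists of a connected graph $G$, and a map
$\phi \colon G \to X$, with the following properties. The group $H$
acts freely on $G$, without inverting edges, and $Y = H \backslash G$
is a finite graph with first Betti number at most $k$. The map $\phi$
is equivariant, and sends each edge to a geodesic segment, possibly of
length zero. Lengths of edges are measured in $X$, and the
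\emph{length} of the carrier is the sum of the lengths of the edges
of $Y$.
\end{definition}

A Cayley graph of $H$ gives a carrier. Choose a carrier whose length
is less than the infimum of all lengths plus $1$. We may delete
vertices of valence one from $Y$, and if two distinct edges of $Y$ meet
at a vertex of valence two, we may replace them by a single geodesic
edge. Neither operation increases the length. We may therefore assume
that either $Y$ is a single loop, or all of its vertices have valence
at least three. In either case $Y$ has at most $2k$ vertices and at
most $3k$ edges. We fix this carrier from now on.

The choice of carrier is used only through the next observation.

\begin{proposition} \label{prop:shortcut}
Let $\sigma$ be an open segment of length $t$ in an edge of $G$, with
endpoints $a$ and $b$. If $p \in G$ is joined to $b$ by a path in
$G \setminus H\sigma$, then $d(\phi(a), \phi(p)) \ge t - 1$.
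\end{proposition}

\begin{proof}
Subdivide $G$ equivariantly at $a$, $b$ and $p$, which changes neither
the length nor the Euler characteristic of $Y$. Delete the orbit of
$\sigma$, and add a free orbit of edges joining $ga$ to $gp$, for
$g \in H$, mapped equivariantly to geodesics. The new graph is
connected, as $ga$ is joined to $gb$ by way of $gp$. Its quotient has
the same Euler characteristic as $Y$, so it is a carrier. The length
has changed by $d(\phi(a), \phi(p)) - t$, and so this number is at
least $-1$.
\end{proof}

We say that an edge of $G$ is \emph{long} if it has length at least
$2R$, and \emph{short} otherwise. A \emph{cluster} is a component of
the graph obtained from $G$ by deleting the interiors of the long
edges. The stabilizer of a cluster acts on it freely, with compact
quotient.

Divide each short edge equivariantly into segments of length at most
$1$, using at most $2R$ new points per edge. We call these points,
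together with the vertices of $G$, the \emph{nodes}. The number of
orbits of nodes is at most
\[ 2k + 6kR \le 10 R \, N(R) = s. \]
As the minimal displacement is at least $2R$, an open ball of radius
$R$ contains the image of at most one node from each orbit. Therefore
\begin{equation} \label{eq:nodes}
\text{at most $s$ nodes map into any open ball of radius $R$.}
\end{equation}
In particular, the image $Z$ of the set of nodes is sparse. A path
between two nodes in a cluster gives a path in $Z$, to which we may
apply Proposition \ref{prop:sparse}.

\subsection{Long edges}

Let $T$ be the graph obtained from $G$ by collapsing each cluster to a
point, so the edges of $T$ are the long edges of $G$. An edge path in
$T$ is \emph{reduced} if no edge is immediately followed by its
reverse. We now show that $T$ is a tree.

\begin{proposition} \label{prop:tree}
The images in $X$ of the midpoints of the edges of a reduced path in
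$T$ form a straight sequence. In particular, $T$ is a tree.
\end{proposition}

We start by considering two consecutive edges.

\begin{claim} \label{claim:turn}
Let $\alpha, \alpha'$ be a reduced path in $T$. Let $x$ and $x'$ be
the midpoints of $\alpha$ and $\alpha'$ in $G$, let $b$ be the terminal
vertex of $\alpha$, and let $o = \phi(x)$. Then
$(\phi(b) | \phi(x'))_o \ge 11$.
\end{claim}

\begin{proof}
Let $a'$ be the initial vertex of $\alpha'$, and let $C$ be the cluster
containing $b$ and $a'$. Let $\sigma$ be the open half edge $(x, b)$,
which has length at least $R$. The cluster $C$ is disjoint from
$H \sigma$, so by Proposition \ref{prop:shortcut}, every point of
$\phi(C)$ is at distance at least $R - 1$ from $o$. Applying
Proposition \ref{prop:sparse} to a path in $C$ from $b$ to $a'$ gives
\begin{equation} \label{eq:across}
(\phi(b) | \phi(a'))_o \ge R - 1 - q \ge 13.
\end{equation}

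Next we show that $d(o, \phi(p)) \ge R - 1$ for every point $p$ of the
half edge $[a', x']$. If $(a', x')$ is not a translate of $\sigma$,
then $[a', x']$ is disjoint from $H \sigma$, and this is again
Proposition \ref{prop:shortcut}. Otherwise, $a' = gb$ and $x' = gx$
for some $g \in H$, and $g \ne 1$ as $\alpha'$ is not the reverse of
$\alpha$. Write $p = gy$, where $y \in [x, b]$ is at distance $t$ from
$x$. There is a path from $y$ to $p$ which runs along $[y, b]$, through
$C$, and then along $[gb, gy]$, and it avoids the orbit of the open
segment $(x, y)$. Proposition \ref{prop:shortcut}, applied to this
segment, gives $d(o, \phi(p)) \ge t - 1$, which is also trivially true
if $t = 0$. On the other hand,
\[ d(o, \phi(p)) \ge d(o, go) - t \ge 2R - t. \]
Averaging the two bounds gives $d(o, \phi(p)) \ge R - \frac12$.

By Proposition \ref{prop:basic}(ii), it follows that
$(\phi(a') | \phi(x'))_o \ge R - 4 \ge 13$. The claim follows from
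this, \eqref{eq:across} and Proposition \ref{prop:basic}(i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Let $a_i$, $o_i$ and $b_i$ be the images in $X$ of the initial vertex,
midpoint and terminal vertex of the $i$-th edge of the path. Claim
\ref{claim:turn}, applied to the path and to its reverse, gives
\[ (b_i | o_{i+1})_{o_i} \ge 11, \qquad (a_i | o_{i-1})_{o_i} \ge 11. \]
The first inequality implies that $d(o_i, o_{i+1}) \ge 11$. As $o_i$
lies on a geodesic from $a_i$ to $b_i$, two applications of Proposition
\ref{prop:basic}(i) give
\[ 0 = (a_i | b_i)_{o_i} \ge
\min \{ 11, (o_{i-1} | o_{i+1})_{o_i} \} - 3, \]
so $(o_{i-1} | o_{i+1})_{o_i} \le 3$, and the sequence is straight.

A cycle in $T$ would give a periodic reduced path, and hence a periodic
straight sequence, contradicting Proposition \ref{prop:straight}. As
$T$ is connected, it is a tree.
\end{proof}

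The case of cyclic subgroups will be useful in its own right.

\begin{proposition} \label{prop:axis}
Every nontrivial $g \in \Gamma$ has infinite order, and there is a
point $o \in X$ such that $(g^i o)_{i \in \Z}$ is straight.
\end{proposition}

\begin{proof}
Apply the construction above to $H = \langle g \rangle$, with $k = 1$.
Then $Y$ is a single loop, so $G$ is a circle or a line. The endpoints
of each edge differ by a generator of $H$, so all edges are long, and
$G = T$. By Proposition \ref{prop:tree}, $G$ is a line, so $g$ has
infinite order, and the images of the midpoints of the edges form the
required sequence.
\end{proof}

\subsection{Clusters}

We return to a general subgroup $H$, and apply Proposition
\ref{prop:sparse} inside a single cluster.

\begin{proposition} \label{prop:ends}
If the stabilizer $\Phi \le H$ of a cluster $C$ is nontrivial, then it
is finitely generated and has more than one end.
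\end{proposition}

\begin{proof}
The group $\Phi$ acts freely and cocompactly on the connected, locally
finite graph $C$. So it is finitely generated, and it suffices to show
that $C$ has more than one end.

Choose $g \ne 1$ in $\Phi$, and let $o$ be the point given by
Proposition \ref{prop:axis}. Let $v$ be a node of $C$, and let
$z = \phi(v)$. By Proposition \ref{prop:straight},
$(g^{-i} o | g^i o)_o \le 6$ for all $i \ge 1$, while
\[ (g^{\pm i} o | g^{\pm i} z)_o \ge d(o, g^{\pm i} o) - d(o,z)
\to \infty. \]
Two applications of Proposition \ref{prop:basic}(i) show that
$(g^{-i} z | g^i z)_o \le 9$ for all large $i$. As $9 + q < R$,
Proposition \ref{prop:sparse} implies that every path in $C$ from
$g^{-i} v$ to $g^i v$ meets the set $B$ of nodes of $C$ which map into
the open ball of radius $R$ about $o$.

The set $B$ is finite by \eqref{eq:nodes}, so only finitely many nodes
lie in $B$ or in bounded components of $C \setminus B$. The nodes
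$g^i v$ are distinct. Hence for large $i$, the nodes $g^{-i} v$ and
$g^i v$ lie in different unbounded components of $C \setminus B$.
\end{proof}

The next result is needed only for the statement about orbit maps. In
it, and in the proof which follows it, we give $G$ and its subgraphs
the path metrics in which each edge has length one.

\begin{proposition} \label{prop:undistorted}
The restriction of $\phi$ to a cluster $C$ is a quasi-isometric
embedding.
\end{proposition}

\begin{proof}
Let $Z_C$ be the image of the nodes of $C$. We first show that bounded
subsets of $Z_C$ are finite. Say that $o \in X$ is \emph{near} if the
open ball $B(o,R)$ meets $Z_C$. Suppose that $o$ is near, and that
$y \in Z_C$ is outside this ball. Follow a path in $Z_C$ from $y$ to
the ball, and stop at its first point $z$ in the ball. This path stays
at distance at least $R - 1$ from $o$, so $(y|z)_o \ge 13$ by
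Proposition \ref{prop:sparse}. Let $o_z$ be the point at distance $10$
from $o$ on a fixed geodesic from $o$ to $z$. Then $o_z$ is near, and
$(y|o_z)_o \ge 10 - \frac32$, so $d(o_z, y) \le d(o,y) - 7$. For each
$o$ there are at most $s$ possibilities for $z$. By induction on $j$,
the set $Z_C \cap B(o, R + 7j)$ is finite for every near point $o$.

By \eqref{eq:nodes}, $\phi$ is finite-to-one on nodes. So up to the
action of the stabilizer of $C$, there are only finitely many pairs of
nodes of $C$ whose images are within distance $2q + 1$. The distance in
$C$ between such a pair is therefore at most some constant $D$.

Now let $v$ and $v'$ be any nodes of $C$, and let
$\ell = d(\phi(v), \phi(v'))$. By Proposition \ref{prop:sparse}, each
point of a geodesic from $\phi(v)$ to $\phi(v')$ is within distance $q$
of $Z_C$. Choosing points along this geodesic at intervals of at most
$1$ shows that $d_C(v,v') \le D(\ell + 1)$. As $\phi$ is Lipschitz,
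this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:chain}]
We show that $H$ is free by induction on its rank, the case of rank
zero being trivial. The group $H$ acts on the tree $T$ without
inversions, with trivial edge stabilizers and finite quotient. By
Bass--Serre theory, $H$ is the free product of a free group and
finitely many cluster stabilizers. Let $\Phi$ be one of these which is
nontrivial. It is a quotient of $H$, so its rank is at most that of
$H$. It is torsion-free by Proposition \ref{prop:axis}, and has more
than one end by Proposition \ref{prop:ends}. By Stallings' theorem
\cite{stallings}, it is either infinite cyclic or a nontrivial free
product. In the second case, Grushko's theorem shows that both factors
have smaller rank than $\Phi$, so they are free by induction. Thus
$\Phi$ is free, and so is $H$.

It remains to consider the orbit maps. The graph $G$ is equivariantly
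quasi-isometric to $H$, so if there are no long edges, Proposition
\ref{prop:undistorted} gives the result. Otherwise, let $x$ be the
midpoint of a long edge, and let $g \in H$ be nontrivial. The geodesic
in $T$ from $x$ to $gx$ passes through a sequence of midpoints
$x = x_0, \ldots, x_m = gx$, whose images $o_i$ form a straight
sequence by Proposition \ref{prop:tree}. There are finitely many orbits
of clusters and of edges, and $d(o_i, o_{i+1}) \ge 11$. So by
Proposition \ref{prop:undistorted} there is a constant $L$, independent
of $g$, such that $d_G(x_i, x_{i+1}) \le L \, d(o_i, o_{i+1})$ for all
$i$. Proposition \ref{prop:straight} now gives
\[ d_G(x, gx) \le \tfrac{11}{2} L \, d(\phi(x), g \phi(x)). \]
Orbit maps are Lipschitz, and any two of them are a bounded distance
apart, so they are all quasi-isometric embeddings.
\end{proof}

\section{Width bounds injectivity radius} \label{section:width}

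Let $M$ be a closed connected $n$-manifold with sectional curvature at
most $-1$, and let $\Gamma = \pi_1 M$. The universal cover
$\widetilde M$ is $\mathrm{CAT}(-1)$, and in particular contractible.
If $M$ has injectivity radius at least $R \ge 1$, then by Theorem
\ref{theorem:free} every subgroup of $\Gamma$ of rank at most $N(R)$ is
free.

\begin{proof}[Proof of Corollary \ref{cor:systole}]
Let $R = \sys(M)/2$, which we may assume is at least $1$. The group
$\Gamma$ is not free, as $H_n(\Gamma; \Z/2) \ne 0$ and $n \ge 2$. So
$r > N(R)$, and hence $R < 1.1 \log r + 23$ by \eqref{eq:log}.
Substituting this into $R < \log r + 2 \log R + 7 \log 10$ gives the
result.
\end{proof}

We say that a subset $U \subset M$ has \emph{free image} if, for each
path component of $U$, the image of its fundamental group in $\Gamma$
is a free group, possibly trivial. This property passes to subsets of
$U$. We shall use the following standard covering argument, and we
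include its proof.

\begin{proposition} \label{prop:cover}
Suppose that $M$ has a finite cover by open sets $U_i$ with free image,
such that each point lies in at most $m + 1$ of the $U_i$. Then
$n \le m + 1$.
\end{proposition}

\begin{proof}
Cover $\widetilde M$ by the components of the preimages of the $U_i$,
and let $K$ be the nerve of this cover. It has dimension at most $m$,
and $\Gamma$ acts on it with free groups as vertex stabilizers. The
vertices of a simplex $\tau$ correspond to distinct indices $i$, so the
stabilizer $\Gamma_\tau$ fixes each of them, and is also a free group.

A partition of unity on $M$ gives an equivariant map
$\widetilde M \to K$, and so a section of the projection
$(\widetilde M \times K)/\Gamma \to M$. Thus $H_n(M; \Z/2)$, which is
nonzero, injects into the equivariant homology group
$H_n^\Gamma(K; \Z/2)$. There is a spectral sequence converging to the
equivariant homology, with
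\[ E^1_{a,b} = \bigoplus_\tau H_b(\Gamma_\tau; \Z/2), \]
where $\tau$ runs over representatives of the orbits of $a$-simplices;
see \cite[VII.7]{brown}. These groups vanish if $a > m$ or $b > 1$, and
so $n \le m + 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:width}]
For (i), let $f$ be a Morse function, and let $B$ be the largest first
Betti number of a component of a regular level set. Suppose, for a
contradiction, that $2B + 1 \le N(R)$. Let $c_1 < \cdots < c_l$ be the
critical values, set $c_0 = -\infty$ and $c_{l+1} = \infty$, and let
\[ U_i = f^{-1} \big( (c_{i-1}, c_{i+1}) \big), \qquad 1 \le i \le l. \]
We show by induction that each $U_i$ has free image.

Choose $t \in (c_{i-1}, c_i)$. The level set $F_t$ is empty if $i = 1$,
and otherwise lies in $U_{i-1}$, so it has free image. A space whose
fundamental group surjects onto a free group of rank $r$ has first
Betti number at least $r$. So the fundamental group of each component
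of $F_t$ has image in $\Gamma$ of rank at most $B$. By Morse theory,
$U_i$ deformation retracts to the union of $F_t$ and a single cell.
The fundamental group of a component of $U_i$ is therefore generated by
the fundamental groups of at most two components of $F_t$, together
with at most one more element. Its image in $\Gamma$ has rank at most
$2B + 1 \le N(R)$, and so is free. This completes the induction.

Each point of $M$ lies in at most two of the $U_i$, so Proposition
\ref{prop:cover} gives $n \le 2$, which is a contradiction.

For (ii), let $f \colon M \to P$ be a piecewise linear map to a compact
polyhedron of dimension $m \le n - 2$. Suppose that the fundamental
group of every component of every fiber has rank at most $N(R)$. Then
every fiber has free image. A fiber is a compact subpolyhedron of $M$,
so it has an open neighborhood which deformation retracts onto it. As
$M$ is compact, each point of $P$ therefore has an open neighborhood
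whose preimage has free image. These neighborhoods have a finite open
refinement in which each point of $P$ lies in at most $m + 1$ sets.
Applying Proposition \ref{prop:cover} to their preimages gives
$n \le m + 1$, which is again a contradiction.
\end{proof}

\end{document}
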